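\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ch}{\widehat C}
\newcommand{\gh}{\hat g}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\af}{\mathfrak a}
\newcommand{\nc}{\mathrm{nc}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\adeg}{\widehat{\deg}\,}

\title{Eigenforms and Teichm\"uller curves in spaces of Hitchin's spectral covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\bf Abstract}\end{center}
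We prove an unconditional finiteness theorem of Zilber--Pink type for Hitchin bases of arbitrary rank and genus. A curve defined over $\Qb$ has, up to scaling, only finitely many spectral covers of given degree whose canonical differential is a simple eigenform for the endomorphisms of the Jacobian. The main step is a bound for the height of the cover which is logarithmic in the norm of the endomorphism. It follows that each point of $\Mcal_g$ is a generic point of only finitely many Teichm\"uller curves. The genericity cannot be dropped: infinitely many Teichm\"uller curves pass through the Fermat sextic.

\tableofcontents

\section{Introduction}

The group $GL_2^+(\R)$ acts on the moduli spaces of Abelian differentials. The closed orbits consist of {\it Veech surfaces} and project to {\it Teichm\"uller curves}; they are dense in every stratum. By a theorem of M\"oller \cite{Mo}, a Veech surface is an eigenform for real multiplication on a factor of its Jacobian. All orbit closures are algebraic \cite{EMM,Fi2}, and all but finitely many of those in a given stratum have rank one \cite{EFW}, in which case they again consist of eigenforms \cite{Fi1}.

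A different class of subvarieties of the strata comes from Hitchin's integrable systems \cite{Hi}. A spectral cover $\Ch$ of a fixed curve $C$ carries a canonical Abelian differential $v$. Bertola and Korotkin \cite{BK} used the resulting map of the Hitchin base to a stratum to derive the variational formulas of the former from those of the latter. It is natural to ask how these two structures meet: which spectral covers of $C$ are eigenforms, and which are Veech surfaces? For the covers $v^2=q$ the second question asks for the Teichm\"uller curves through the point $C\in\Mcal_g$. Such intersections are unlikely. The differentials $q$ form a projective space of dimension $3g-4$, while $6g-8$ equations are needed to place the class of $v$ in a given plane of the anti-invariant cohomology.

In this paper we call $v$ a {\it simple eigenform} if it is an eigenvector of all endomorphisms of the Jacobian and its eigenvalue is simple for one of them. Our main result (Theorem \ref{main}) is that {\it a curve over $\Qb$ has, up to scaling, only finitely many spectral covers of given degree for which $v$ is a simple eigenform}. The spectral curves may be singular, the endomorphism rings are arbitrary, and no subvarieties of the Hitchin base have to be excluded. We deduce that each point of $\Mcal_g$ is a generic point of only finitely many Teichm\"uller curves. For non-arithmetic Teichm\"uller curves we also remove the genericity assumption: all but finitely many of those through $C$ come from finitely many one-parameter families of differentials with a constant Abelian surface (Theorem \ref{teich}).

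A Zilber--Pink conjecture for strata was proposed by Klingler and Lerer \cite{KL}. Unlikely intersections were applied to the finiteness of Teichm\"uller curves in \cite{BHM}, and the geometric side of the theory for orbit closures was developed in \cite{BU}. For isolated points the usual obstacle is an upper bound for the height. The closest results known to us concern curves in Shimura varieties: the asymmetric curves of Habegger and Pila \cite{HP}, the degenerating curves of Daw and Orr \cite{DO}, and, very recently, all Hodge generic curves in $\mathcal A_2$ \cite{OA}. On the Hitchin base we obtain a height bound in every dimension (Theorem \ref{height}). The line spanned by $v$ is negative because the base curve is fixed, the Hodge bundle is nef, and an endomorphism almost splits the first off the second. Playing two heights against each other in this way goes back to \cite{HP}; other estimates for slopes of the Hodge bundle are in \cite{Ga}. We then follow the strategy of Pila and Zannier \cite{PZ}. Its geometric step is controlled by the fact, used throughout \cite{BK}, that the variations of $v$ are holomorphic differentials.

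We do not treat all eigenforms. If the factor of the Jacobian which carries $v$ is repeated, the finiteness can fail (Proposition \ref{fermat}), and we do not classify the arithmetic Teichm\"uller curves through $C$ for which such a repetition occurs.

\section{Spaces of spectral covers and eigenforms}

Let $C$ be a smooth projective curve defined over $\Qb\subset\C$, and let $P\subset C(\Qb)$ be a finite set, possibly empty. Denote by $\Omega_\ell$ the space of $\ell$-differentials which are holomorphic outside $P$ and have poles of order less than $\ell$ on $P$. A point $(Q_1,\dots,Q_n)$ of the Hitchin base $\Mcal_H^n=\bigoplus_{\ell=1}^n\Omega_\ell$ defines the equation
\begin{equation}\label{spcov}
v^n+Q_1v^{n-1}+\dots+Q_n=0 .
\end{equation}
We call it a {\it spectral cover} of degree $n$ if \eqref{spcov} is irreducible and $Q_n\ne0$. Let $\Ch\to C$ be the normalization of the curve \eqref{spcov}, let $\gh$ be its genus and $J$ its Jacobian. The bound on the poles makes $v$ square integrable, so $v$ is a holomorphic differential on $\Ch$. Two covers are {\it proportional} if they are related by $Q_\ell\mapsto \lambda^\ell Q_\ell$.

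Choose linear coordinates $u_j$ over $\Qb$ on the spaces $\Omega_\ell$, and write $\ell_j=\ell$ if $u_j$ is a coordinate on $\Omega_\ell$. Every spectral cover is proportional to a {\it normalized} one, for which some $u_j$ equals $1$.

By a {\it family} we mean a smooth irreducible quasi-projective variety $Y$ over $\Qb$, a morphism $Q:Y\to\Mcal_H^n$ with values in spectral covers, and a smooth projective family of the corresponding curves $\Ch_b$, $b\in Y$, such that:
\begin{enumerate}
\item[(a)] $dQ$ is injective, and one of the coordinates, denoted $u_0$, is identically $1$ on $Y$;
\item[(b)] near each point of the total space the projection to $C$ has the form $\xi=\xi_0(b)+\zeta^e$, where $\xi$ is a fixed coordinate on $C$, $\zeta$ is a coordinate along the fibres, and $\xi_0$ is constant if the point lies over $P$.
\end{enumerate}
By generic smoothness and induction on the dimension, finitely many families exhaust the normalized covers of degree $n$. Finite \'etale covers and smooth irreducible locally closed $\Qb$-subvarieties of a family are again families.

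Put $H_b=H^1(\Ch_b,\Q)$ and $F_b=H^0(\Ch_b,K_{\Ch_b})\subset H_b\otimes\C$. Denote by $\nabla$ the Gauss--Manin connection and by $\theta_t:F_b\to\overline F_b$ the Higgs field in the direction $t\in T_bY$. The next statement is a version of \cite[Proposition 2.1]{BK}.

\begin{proposition}\label{var}
For every $t\in T_bY$ we have $\nabla_tv\in F_b$, that is, $\theta_tv=0$. If $\nabla_tv\in\C v$, then $t=0$.
\end{proposition}

\begin{proof}
Let $\dot v$ be the derivative of $v$ along $t$ at fixed $\xi$. It represents $\nabla_tv$, since the periods can be computed on cycles with fixed projection to $C$. Away from $P$ we have $v=y(\zeta,b)\,d\xi$ with $y$ holomorphic, and
$$
\dot v=\big(e\zeta^{e-1}\partial_ty-(\partial_t\xi_0)\,\partial_\zeta y\big)\,d\zeta
$$
is holomorphic. Over $P$, fixing $\xi$ is the same as fixing $\zeta$, so $\dot v$ is holomorphic there too. If $\dot v=\lambda v$, then $\partial_tQ_\ell=\ell\lambda Q_\ell$. Since $u_0\equiv1$, this gives $\lambda=0$, and then $t=0$ by (a).
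\end{proof}

In particular $\gh\ge2$ whenever $\dim Y>0$.

We say that $v$ is an eigenform of $\varphi\in\End J$ {\it with simple eigenvalue} if $\varphi v=\alpha v$, where $\alpha$ is a simple root of the characteristic polynomial of $\varphi$ on $H^0(\Ch,K_{\Ch})$. We say that $v$ is a {\it simple eigenform} if this holds for some $\varphi$ and, in addition, the line $\C v$ is preserved by all of $\End J$. For example, this is the case if $v$ is pulled back from an elliptic curve which occurs only once in $J$ up to isogeny.

\begin{theorem}\label{main}
Let $C$, $P$ and $n$ be fixed. Up to proportionality there are only finitely many spectral covers of degree $n$ for which $v$ is a simple eigenform.
\end{theorem}

We shall prove a slightly more general statement, which refers to a factor of the Jacobian. Let $p$ be a rational idempotent endomorphism of the family of Jacobians over $Y$ such that $pv=v$. Call $b\in Y(\C)$ {\it special} if $\C v_b$ is preserved by $p\,\End(J_b)\,p$ and the eigenvalue is simple for some element of this set. Theorem \ref{main} is the case $p=1$ of the following.

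\begin{theorem}\label{famthm}
Every family contains only finitely many special points.
\end{theorem}

\section{Heights on spaces of spectral covers}\label{sech}

Let $Y$ be a family defined over a number field $k$. For $b\in Y(\Qb)$ let $h(b)$ be $1$ plus the absolute logarithmic Weil height of the tuple $(u_j(b))$. For an endomorphism $\varphi$ of a Jacobian put $|\varphi|^2=\operatorname{tr}(\varphi\varphi^\dagger)$, where $\dagger$ is the Rosati involution and the trace is taken on $H^1$. This norm is invariant under Galois conjugation, it is at least $1$ for $\varphi\ne0$, and it bounds the operator norm of $\varphi$ in the Hodge metric. The letter $c$ stands for positive constants, not always the same, which do not depend on $b$ or $\varphi$.

\begin{theorem}\label{height}
Let $b\in Y(\Qb)$, and let $v_b$ be an eigenform of $\varphi\in\End J_b$ with simple eigenvalue. Then
$$
h(b)\le c\,\log(2+|\varphi|).
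$$
\end{theorem}

By induction on the dimension we may assume that $\dim Y>0$ and replace $Y$ by a finite \'etale cover of a dense open subset. The stack of stable curves over $\mathbb Z$ has a finite cover by a projective scheme \cite[2.24]{dJ}. Using this and resolution of singularities, and enlarging $k$, we arrange the following.
\begin{itemize}
\item $Y=\overline Y\setminus D$, where $\overline Y$ is smooth and projective and $D$ has normal crossings.
\item The family extends to a stable curve over a projective $\mathcal O_k$-model of $\overline Y$. We denote its Hodge bundle by $\Ecal$, and the restriction of $\Ecal$ to $\overline Y$ by $E$.
\item The line $\C v$ extends to a line subbundle $\eta\subset E$.
\end{itemize}
For $b\in Y(K)$ the lattice $\Ecal_b$ is the cotangent space of the N\'eron model of $J_b$, so it is preserved by all endomorphisms defined over $K$. The bundle $E$ is nef \cite[Theorem 4.3]{Ko}.

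For each embedding of $k$ choose a smooth metric on Deligne's extension of $H$, which contains $E$, and a local height function $\Lambda\ge2$ of the divisor $D$. The norm estimates of \cite{Sc,CKS} give
\begin{equation}\label{norms}
(c\Lambda^{c})^{-1}\,\|\cdot\|_{\rm smooth}\le\|\cdot\|_{\rm Hodge}\le c\Lambda^c\,\|\cdot\|_{\rm smooth}.
\end{equation}
Since $Q$ is quasi-finite, every height on $\overline Y$ is at most $c\,h(b)$ on $Y(\Qb)$. Applying this to $D$, and then to $\det E$ together with \eqref{norms}, we get for $b\in Y(K)$
\begin{equation}\label{avg}
\frac1{[K:\Q]}\sum_{\sigma:K\to\C}\Lambda(b^\sigma)\le c\,h(b),\qquad h_F(J_b)\le c\,h(b),
\end{equation}
where $h_F$ is the stable Faltings height. Below, $\adeg$ is the normalized Arakelov degree computed with the smooth metric, and $\eta_b=Kv_b\cap\Ecal_b$. For the proof of Theorem \ref{height} we need the following lemma.

\begin{lemma}\label{slopes}
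{\rm(i)} We have $\adeg\eta_b\le -h(b)/n!+c$.

{\rm(ii)} For each $\varepsilon>0$ there is $c(\varepsilon)$ such that $\adeg L\ge-\varepsilon h(b)-c(\varepsilon)$ for every torsion free quotient $L$ of $\Ecal_b$ of rank one.
\end{lemma}

\begin{proof}
(i) Fix a coordinate disc in $C\setminus P$. Up to sign, $Q_\ell/d\xi^\ell$ is an elementary symmetric function of the values of $v/d\xi$ on the $n$ sheets. Hence $\|v\|^2_{\rm Hodge}$ is at least a constant times the integral of $|Q_\ell|^{2/\ell}$ over the disc. This integral is a continuous homogeneous function on $\Omega_\ell$ which vanishes only at the origin. Therefore
$$
|u_j|^{1/\ell_j}\le c\,\|v\|_{\rm Hodge}.
$$
By \eqref{norms}, the sections $u_j^{n!/\ell_j}v^{-n!}$ of $\eta^{-n!}$ grow at most like a power of $\Lambda$ along $D$, so they are regular on $\overline Y$. The section with $j=0$ has no zeros on $Y$. The function $-n!\,\adeg\eta_b$ is a height for $\eta^{-n!}$. Off the base locus of these sections it is therefore bounded below, up to a constant, by the height of the tuple $(u_j(b)^{n!/\ell_j})$, and this is at least $h(b)-1$.

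(ii) The quotient $L$ is a point of the bundle of rank one quotients of $E$, and $\adeg L$ is its height with respect to $\mathcal O(1)$. This line bundle is nef and relatively ample. If $M$ is ample on $\overline Y$, then $\mathcal O(1)+\delta M$ is ample for every rational $\delta>0$, so its height is bounded below. It remains to use $h_M\le c\,h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
Take $K$ so large that $b$, $\varphi$ and the eigenvalues $\alpha,\beta_1,\dots,\beta_{\gh-1}$ of $\varphi$ on $F_b$ are defined over $K$. The eigenvalues are algebraic integers, so
$$
\Pi=(\varphi-\beta_1)\cdots(\varphi-\beta_{\gh-1})
$$
preserves $\Ecal_b$. Since $\alpha$ is simple, $\Pi\neq0$ and its image lies in $\eta_b$. At each complex embedding the Hodge norm of $\Pi$ is at most $(2|\varphi|)^{\gh}$. Put $L=\Ecal_b/\ker\Pi$. The nonzero map $L\to\eta_b$, together with \eqref{norms}, \eqref{avg} and the concavity of the logarithm, gives
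$$
\adeg L\le\adeg\eta_b+\gh\log(2|\varphi|)+c\log h(b)+c .
$$
Now apply Lemma \ref{slopes} with $\varepsilon=1/(2\,n!)$.
\end{proof}

We combine this with the endomorphism estimate of Masser and W\"ustholz \cite{MW} (for the dependence on the degree see also \cite{DO}). For a principally polarized Abelian variety $A$ over a number field $K$, the discriminant of the geometric endomorphism ring with respect to $|\cdot|$ is at most $c\max([K:\Q],h_F(A))^c$, where $c$ depends only on $\dim A$.

\begin{corollary}\label{orbit}
Let $b\in Y(\Qb)$ be special and $d=[k(b):k]$. Then $h(b)\le c\log(2d)$, and $v_b$ is an eigenform with simple eigenvalue of some $\varphi\in\End J_b$ with $|\varphi|\le c\,d^{\,c}$.
\end{corollary}

\begin{proof}
By the estimate just quoted, \eqref{avg} and Minkowski's second theorem, $\End J_b\otimes\Q$ has a basis of at most $4\gh^2$ endomorphisms of norm at most $c(d\,h(b))^c$. Multiply them on both sides by a fixed integral multiple of $p$. We obtain endomorphisms $\varphi_i$ which satisfy a bound of the same form and span $p(\End J_b\otimes\Q)p$. All of them preserve $\C v_b$.

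The eigenvalue of $\sum x_i\varphi_i$ on $v_b$ is simple exactly when a certain polynomial of degree $\gh-1$ in the $x_i$ does not vanish. This polynomial is not identically zero because $b$ is special. So it is nonzero at a point with integer coordinates between $0$ and $\gh$. The resulting $\varphi$ satisfies $|\varphi|\le c(d\,h(b))^c\le c\,(d\log(2+|\varphi|))^c$, and both claims follow from Theorem \ref{height}.
\end{proof}

\section{Monodromy and families of eigenforms}

Let $\g$ be the Lie algebra of the algebraic monodromy group of $H$. After a finite \'etale cover this group is connected, which we assume from now on. For an ideal $\af\subset\g$, let $\af^{\nc}$ be the sum of the non-compact simple ideals of $\af_\R$. We use the following standard facts \cite{De,An}.
\begin{enumerate}
\item[(M1)] The algebra $\g$ is semisimple. Each simple ideal $\s\subset\g_\R$ is absolutely simple and is a sub-variation of Hodge structure of $\End H_\R$. If $\s$ is compact, it has type $(0,0)$. Otherwise $\s_\C$ is generated by $\s^{-1,1}$ and its conjugate $\s^{1,-1}$.
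\item[(M2)] The Higgs field takes values in $\g^{-1,1}$. Its component $\theta^\s$ in a non-compact $\s$ is not identically zero, and $\af^{\nc}\ne0$ for every nonzero rational ideal $\af$.
\item[(M3)] The Hodge generic points form the complement of a countable union of proper closed subvarieties. If an irreducible subvariety $Y'$ contains such a point, the monodromy algebra of the smooth part of $Y'$ is a rational ideal of $\g$.
\item[(M4)] A sub-variation with finite monodromy has locally constant Hodge filtration.
\end{enumerate}
(The last two claims of (M2) follow from the Zariski density of the monodromy. If $\theta^\s\equiv0$, the monodromy preserves the Hodge metric on $\s$. If $\af^{\nc}=0$, it acts on $\af$ through a discrete bounded group.)

Let $U\subset Y(\C)$ be a simply connected open set, over which we identify all $H_b$ with one space $H$. Call a pair $(\psi,b)\in\End H_\R\times U$ {\it admissible} if $\psi F_b\subset F_b$ and $v_b$ is an eigenvector of $\psi|_{F_b}$ with a simple eigenvalue $\alpha$. Then $\psi$ also preserves $\overline F_b$.

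\begin{lemma}\label{discrete}
For a fixed $\psi$, the points $b\in U$ such that $(\psi,b)$ is admissible form a discrete set. So do the points at which $\C v_b$ is a given line of $H_\C$.
\end{lemma}

\begin{proof}
Both sets are locally complex analytic. Along an arc in the first set the eigenvalue is constant, so $\nabla_tv\in\ker(\psi-\alpha)\cap F_b=\C v$ for each tangent vector $t$ of the arc. Along an arc in the second set $\nabla_tv\in\C v$ as well. By Proposition \ref{var} the arc is constant.
\end{proof}

Thus the points $b$ at which $v_b$ is an eigenform of some endomorphism with simple eigenvalue form a countable set. This set is invariant under $\operatorname{Aut}(\C/k)$, so {\it all such points are algebraic}.

Next we study admissible pairs which move with $\psi$. The tool is the Ax--Schanuel theorem for period torsors \cite{BT,BCFN}, which we use in the following form. Let $S$ be a smooth irreducible variety with a polarized integral variation of Hodge structure, and let $G'$ be the identity component of its algebraic monodromy group. The comparison of the de Rham and Betti fibres defines a leaf in the algebraic bundle of frames. Its Zariski closure is locally the orbit of the leaf under $G'(\C)$. {\it If an irreducible analytic germ of dimension $m$ in the leaf has Zariski dense projection to $S$, then its Zariski closure has dimension at least $m+\dim G'$.}

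\begin{proposition}\label{AS}
Let $N\subset\End H_\R$ be a connected Nash submanifold, and let $f:N\to U$ be a real analytic map such that all pairs $(\psi,f(\psi))$ are admissible. Let $Y'$ be the Zariski closure of $f(N)$, and let $\g'$ be the monodromy algebra of its smooth part. Then some $\psi\in N$ commutes with $\g'^{\,\nc}$.
\end{proposition}

\begin{proof}
Let $S$ be a smooth dense open subset of the Zariski closure of the graph of $f$ in $\End H_\C\times Y'$, lying over the smooth part of $Y'$. Since $S\to Y'$ is dominant, its monodromy algebra is $\g'$. Shrinking $N$ does not change the Zariski closures, so we may assume that the graph lies in $S$.

The complexification of the graph is a germ of dimension $\dim N$. Lift it to the leaf, and let $W$ be the Zariski closure of the lift. Then $\dim W\ge\dim N+\dim\g'$. The Zariski closure of $N$ has dimension $\dim N$. Hence the fibres of $W$ over $\End H_\C$ have dimension at least $\dim\g'$ at each of their points.

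Fix $\psi\in N$ and $b=f(\psi)$. Near the corresponding point of the leaf, the fibre of $W$ over $\psi$ consists of pairs $(b',x)\in Y'\times G'(\C)$ close to $(b,1)$. The conditions that $\psi$ preserve the Hodge subspace and the line of $v$ are algebraic on the bundle of frames, so they hold on $W$. Therefore these pairs satisfy
$$
(\psi-\alpha)\,xv_{b'}=0,\qquad \psi(xF_{b'})\subset xF_{b'} .
$$
The linearization of these equations is the map $R:T_bY'\oplus\g'_\C\to H_\C\oplus\operatorname{Hom}(F_b,\overline F_b)$,
$$
R(t,X)=\Big((\psi-\alpha)(\nabla_tv+Xv),\ \big[\psi,\ \theta_t+X^{-1,1}\big]\Big).
$$
Its kernel has dimension at least $\dim\g'$, so its rank is at most $\dim Y'$. On the other hand, Proposition \ref{var} and the simplicity of $\alpha$ show that the map $t\mapsto(\psi-\alpha)\nabla_tv$ is injective. Hence the image of $R$ equals $R(T_bY'\oplus0)$.

Take $X\in\g'^{\,-1,1}$ and write $R(0,X)=R(t,0)$. Then $(\psi-\alpha)Xv=(\psi-\alpha)\nabla_tv$. The left side lies in $\overline F_b$ and the right side in $F_b$, so both vanish and $t=0$. The second component now gives $[\psi,X]=0$. Since $\psi$ is real, it also commutes with $\g'^{\,1,-1}$. By (M1), applied to $Y'$, it commutes with $\g'^{\,\nc}$.
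\end{proof}

For a rational $\psi$ such a commutation relation is very restrictive.

\begin{lemma}\label{rational}
Let $(\psi,b)$ be admissible with $\psi\in\End H$ rational. Assume that $\theta^\s\ne0$ at $b$ for every non-compact simple ideal $\s\subset\g_\R$. If $\af$ is a $\Q$-simple ideal of $\g$ and $\psi$ commutes with $\af^{\nc}$, then $\af v_b=0$.
\end{lemma}

\begin{proof}
The largest ideal of $\af_\R$ commuting with $\psi$ is nonzero and defined over $\Q$, so it equals $\af_\R$. Hence $\af$ preserves
$$
V=\ker(\psi-\alpha)=\C v\oplus(V\cap\overline F_b).
$$
Let $\s$ be a simple ideal of $\af_\R$. If $\s$ is compact, it preserves the line $V\cap F_b$ and therefore annihilates $v$.

Otherwise choose $t$ with $\theta_t^\s\ne0$. By Proposition \ref{var}, $\sum_{\s'}\theta_t^{\s'}v=0$, where $\s'$ runs over the simple ideals of $\g_\R$. The terms of this sum are orthogonal in the Hodge metric. Indeed, the adjoint of $\theta_t^{\s'}$ lies in $\s'^{\,1,-1}$, so it annihilates $v$ and commutes with the other components. Thus $\theta^\s_tv=0$. Since $\theta_t^\s$ also annihilates $\overline F_b$, it acts on $V$ by zero. As $\s_\C$ is simple, all of $\s$ acts on $V$ by zero.
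\end{proof}

\section{Finiteness of simple eigenforms}

In this section we prove Theorem \ref{famthm}. Special points are algebraic, so their Zariski closure is defined over $\Qb$. It is therefore enough to show that they are not Zariski dense in a family $Y$ of positive dimension. This statement is not affected by passing to a finite \'etale cover of a dense open subset. So we assume that the monodromy group is connected and that $Y=\overline Y\setminus D$ as in Section \ref{sech}.

\subsection{The definable sets}
Let $\g_0$ be the sum of the $\Q$-simple ideals of $\g$ which annihilate $v$ at all points of $Y$, and let $\af_1,\dots,\af_r$ be the remaining $\Q$-simple ideals. The subspace $H_0\subset H$ annihilated by $\g_0$ is a rational sub-variation which contains $v$. Put
$$
\Phi(b)=F_b\cap(H_0\otimes\C).
$$
Let $Y_1$ be the set of points at which $\af_jv=0$ for some $j$, or $\theta^\s=0$ for some non-compact $\s$. Flat subbundles are algebraic, so $Y_1$ is Zariski closed, and $Y_1\neq Y$ by (M2).

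``Definable'' will refer to the o-minimal structure $\R_{\rm an,exp}$. Cover $Y(\C)$ by finitely many sets $U$, each a product of discs and sectors in local coordinates adapted to $D$. On $U$ a flat integral frame of $H$ differs from a holomorphic frame of Deligne's extension by a matrix which is polynomial in the logarithms of the coordinates. Hence $F_b$, $\C v_b$ and $\Phi(b)$ are definable functions of $b\in U$, and \eqref{norms} also holds for the Euclidean norm of the flat frame. By Lemma \ref{discrete} and o-minimality,
\begin{equation}\label{lines}
\text{each line of $H_\C$ equals $\C v_b$ for at most $c$ points $b\in U$.}
\end{equation}

Consider the definable set
$$
Z_U=\big\{(\psi,b)\ \text{admissible}:\ [\psi,\af_j^{\nc}]\ne0\ \text{ for } j=1,\dots,r\big\}.
$$
Its projection to $\End H_\R$ has finite fibres by Lemma \ref{discrete}. By analytic cell decomposition \cite{DM}, $Z_U$ is a finite union of graphs of definable analytic maps $f:\Sigma\to U$, where each $\Sigma\subset\End H_\R$ is an analytic cell.

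We use the theorem of Pila and Wilkie \cite{PW} in the form given in \cite[Theorem 3.6]{Pi}. {\it For every $\varepsilon>0$ there is a definable family of subsets $B\subset\Sigma$, called blocks, such that each block coincides with a semi-algebraic set near each of its points, and the integer points of $\Sigma$ with coordinates bounded by $T\geq 1$ lie in at most $c(\varepsilon)T^\varepsilon$ blocks.}

Call a point $\psi$ of a block $B$ {\it stationary} if $\Phi\circ f$ is constant on a neighbourhood of $\psi$ in $B$. The values of $\Phi\circ f$ at the stationary points of $B$ form a countable definable set. This set is therefore finite, and its size is bounded independently of $B$. Let $\Delta_\varepsilon\subset Y(\C)$ be the set of all points $f(\psi)$, where $\psi$ is a non-stationary point of some block, for any of the finitely many $U$ and $\Sigma$. It is definable.

\begin{lemma}\label{thin}
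The set $\Delta_\varepsilon$ is not Zariski dense in $Y$.
\end{lemma}

\begin{proof}
We first show that $\Delta_\varepsilon$ contains no Hodge generic point. Let $\psi_0\in B$ be non-stationary. A neighbourhood of $\psi_0$ in $B$ is covered by finitely many connected Nash manifolds in $B$, each having $\psi_0$ in its closure. On one of them, $N$, the map $\Phi\circ f$ is not constant. The Zariski closure $Y'$ of $f(N)$ contains $f(\psi_0)$.

Suppose that $f(\psi_0)$ is Hodge generic. By (M3), $\g'$ is a rational ideal of $\g$. By Proposition \ref{AS} and the definition of $Z_U$, it contains none of the $\af_j$. Thus $\g'\subset\g_0$, and $H_0$ has finite monodromy on the smooth part of $Y'$. By (M4) the analytic map $\Phi\circ f$ is constant on an open subset of $N$, hence on $N$. This is a contradiction.

So $\Delta_\varepsilon$ lies in a countable union of proper closed subvarieties. It is a finite union of connected real analytic manifolds. By Baire's theorem and analyticity, each of these lies in a single one of the subvarieties.
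\end{proof}

\subsection{Counting Galois conjugates}

\begin{lemma}\label{few}
The map $\Phi$ takes any given value at no more than $c$ special points of $U$.
\end{lemma}

\begin{proof}
The idempotent $p$ is flat, so it preserves $H_0$. The value of $\Phi$ determines the Hodge structure on $pH_0$, and hence its algebra $\mathcal R$ of rational endomorphisms. Let $b$ be a special point with this value of $\Phi$. Polarizable Hodge structures are semisimple, so each element of $\mathcal R$ extends to an element of $p(\End J_b\otimes\Q)p$. Hence $\mathcal R$ preserves $\C v_b$.

A complex polynomial in an endomorphism with simple eigenvalue projects $F_b$ onto $\C v_b$. Composing it on both sides with a rational Hodge projector onto $pH_0$, we obtain an element of $\mathcal R\otimes\C$ which projects $p\Phi(b)$ onto $\C v_b$. Therefore $\C v_b$ is a full isotypic component of the $\mathcal R\otimes\C$-module $p\Phi(b)$. There are at most $\gh$ such lines, and the claim follows from \eqref{lines}.
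\end{proof}

\begin{proof}[Proof of Theorem \ref{famthm}]
Let $b$ be special, let $d=[k(b):k]$, and let $\varphi$ be given by Corollary \ref{orbit}. The $d$ conjugates $b^\sigma$ of $b$ over $k$ are special (we take $p$ to be defined over $k$). They carry endomorphisms $\varphi^\sigma$ with the same norm as $\varphi$. By \eqref{avg} we have $\Lambda(b^\sigma)\le c\,d\,h(b)\le c\,d^2$. If $b^\sigma\in U$, it follows from \eqref{norms} that $\varphi^\sigma$ is given in the flat frame by an integer matrix $\psi_\sigma$ with entries bounded by
$$
T=c\,d^{\,\kappa},
$$
where $c$ and $\kappa$ depend only on $Y$ and $p$. Put $\varepsilon=1/(2\kappa)$.

By Lemma \ref{thin}, the algebraic points of $Y_1\cup\Delta_\varepsilon$ lie in a proper closed subset of $Y$ defined over $\Qb$. Let $Y_2\ne Y$ be the union of its finitely many conjugates over $k$, and assume that $b\notin Y_2$. Then no $b^\sigma$ lies in $Y_1\cup\Delta_\varepsilon$.

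Since $b^\sigma\notin Y_1$, Lemma \ref{rational} shows that $(\psi_\sigma,b^\sigma)\in Z_U$. Thus $b^\sigma=f(\psi_\sigma)$ for one of our maps $f$, and $\psi_\sigma$ lies in one of at most $cT^\varepsilon$ blocks. Since $b^\sigma\notin\Delta_\varepsilon$, it is a stationary point of this block. Hence $\Phi$ takes at most $cT^\varepsilon$ values on the conjugates of $b$ in $U$. Lemma \ref{few} now gives
$$
d\le c\,T^{\varepsilon}\le c\,d^{1/2}.
$$
So $d$ is bounded, and then $h(b)$ is bounded by Corollary \ref{orbit}. By Northcott's theorem there are only finitely many special points outside $Y_2$. Therefore the special points are not Zariski dense in $Y$.
\end{proof}

\section{Teichm\"uller curves through a given point}

\subsection{Veech surfaces}
Let $(\Ch,v)$ be a Veech surface with trace field $\mathbb K$; it is called arithmetic if $\mathbb K=\Q$. By \cite[Theorem 2.7]{Mo}, the smallest rational subspace of $H^1(\Ch)$ whose complexification contains $v$ corresponds to a factor of $J$ of dimension $[\mathbb K:\Q]$. This factor has real multiplication by $\mathbb K$, and $v$ is an eigenform. Extending a suitable generator of $\mathbb K$ by zero, we obtain an endomorphism of $J$ for which the eigenvalue of $v$ is simple.

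Call the Veech surface {\it generic} if every endomorphism of $J$ deforms along its Teichm\"uller disc. All but countably many points of a Teichm\"uller curve are generic.

\begin{lemma}\label{veech}
A generic Veech surface is a simple eigenform.
\end{lemma}

\begin{proof}
The affine group acts on the lattice of endomorphisms which deform along the disc, and it preserves the norm $|\cdot|$. So these endomorphisms commute with some hyperbolic element of the affine group. The largest and the smallest eigenvalues of this element on $H^1(\Ch,\R)$ are simple \cite[Theorem 5.3]{Mc1}. Their eigenvectors span the same plane as $\operatorname{Re}v$ and $\operatorname{Im}v$. Hence $\End J$ preserves this plane and its $(1,0)$-part $\C v$.
\end{proof}

By Theorem \ref{main}, for each $n$ only finitely many spectral covers of $(C,P)$ of degree $n$, up to proportionality, are generic Veech surfaces.

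Now let $C$ have genus $g\ge2$ and let $P=\emptyset$. A holomorphic quadratic differential $q\ne0$ defines the spectral cover $v^2=q$, or a cover of degree one if $q$ is a square. It generates a Teichm\"uller curve if and only if $(\Ch,v)$ is a Veech surface. We say that $C$ is a generic point of this curve if $(\Ch,v)$ is generic.

\begin{theorem}\label{teich}
Let $C$ be any complex point of $\Mcal_g$, $g\ge2$.

{\rm(i)} There are only finitely many Teichm\"uller curves of which $C$ is a generic point.

{\rm(ii)} All but finitely many non-arithmetic Teichm\"uller curves through $C$ are generated by differentials lying on finitely many algebraic curves in $\mathbb PH^0(C,K_C^2)$. Along each of these curves, $v$ is pulled back from a fixed Abelian surface with non-commutative endomorphism ring.
\end{theorem}

Part (ii), and nothing else in this paper, relies on two further results. The first is \cite[Theorem 1.5]{EFW}: in a given stratum, all but finitely many non-arithmetic Teichm\"uller curves lie in a finite union of orbit closures of rank two and degree one. The second is the main theorem of the recent preprint \cite{OA}: a Hodge generic curve in $\mathcal A_2$ defined over $\Qb$ meets the union of all special subvarieties of dimension at most one in finitely many points.

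\begin{proof}
Teichm\"uller curves are defined over $\Qb$ \cite{Mc2}. So if two of them pass through $C$, then $C$ is defined over $\Qb$, and we may assume this. Part (i) then follows from Lemma \ref{veech} and Theorem \ref{main}.

For (ii), let $\mathcal V$ be the set of normalized covers, as above, which are non-arithmetic Veech surfaces. These are algebraic points by the remark after Lemma \ref{discrete}. Let $Y$ be a family of positive dimension in which $\mathcal V$ is Zariski dense. We freely shrink $Y$ and pass to finite \'etale covers; in particular, $Y$ maps to a single stratum. Along a Teichm\"uller curve the plane spanned by $v$ and $\bar v$ is flat, so by Proposition \ref{var} each Teichm\"uller curve meets $Y$ in a finite set. Hence $Y$ maps to an orbit closure of rank two and degree one, these being algebraic.

On such an orbit closure $v$ lies in a rational sub-variation $H'$ of rank four \cite{Fi1}. Let $p$ be the orthogonal projector onto $H'$, and let $A\to Y$ be the corresponding family of Abelian surfaces. By Proposition \ref{var}, $T_bY$ injects into $(F_b\cap H'_\C)/\C v$, so $Y$ is a curve. For $b\in\mathcal V$ the surface $A_b$ has multiplication by a real quadratic field with eigenform $v_b$. If $\End A_b$ is commutative, $b$ is therefore special. By Theorem \ref{famthm}, $\End A_b$ is non-commutative for infinitely many $b$.

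After an isogeny, $A$ defines a map $Y\to\mathcal A_2$. It remains to show that this map is constant. Suppose it is not. Points with non-commutative endomorphism ring lie on special subvarieties of dimension at most one, so by \cite{OA} the image lies in a proper special subvariety. Every proper special subvariety of $\mathcal A_2$ lies in a Humbert surface. Hence $H'_\R$ is the sum of two sub-variations of rank two; write $v=v_1+v_2$ accordingly. If one component vanished identically, we would have $\nabla v\in\C v$, contrary to Proposition \ref{var}. So $v_1$ and $v_2$ generically span the two Hodge lines. Since $\theta v_1=\theta v_2=0$, the Higgs field of $H'$ vanishes, and the map is constant after all.
\end{proof}

\subsection{The Fermat sextic}
The following example shows that the genericity assumption in Theorem \ref{teich}(i) is necessary. It also shows that Theorem \ref{main} becomes false if one only asks for a single endomorphism with simple eigenvalue. The Abelian differentials which appear in it are pullbacks of the cyclic forms of type $(1,1,1,9)$ studied in \cite{EMMW}.

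\begin{proposition}\label{fermat}
Let $C$ be the curve $x^6+y^6=1$. For a dense set of $t\in\C$ the differential
$$
q_t=(x^6-t)\,\frac{dx^2}{y^{10}}
$$
generates an arithmetic Teichm\"uller curve. In particular, infinitely many Teichm\"uller curves pass through $C\in\Mcal_{10}$.
\end{proposition}

\begin{proof}
The form $dx/y^5$ is holomorphic, with triple zeros at the six points at infinity. So for $t\ne0,1$ the differential $q_t$ is holomorphic with $36$ simple zeros. The spectral cover is $w^2=x^6-t$, and
$$
v=\frac{w\,dx}{y^5},\qquad \partial_tv=-\frac{dx}{2wy^5}
$$
are independent holomorphic differentials on it.

The group $\mu_6\times\mu_6\times\mu_2$ acts on $(x,y,w)$. The quotient is the line with coordinate $x^6$, and the branch points are $0,1,t,\infty$. Both differentials transform by the same nontrivial character $\chi$, whose values are sixth roots of unity. Since there are four branch points, the $\chi$-eigenspace $H_\chi\subset H^1(\Ch,\C)$ has dimension at most two, so it is spanned by $v$ and $\partial_tv$. Hence the multivalued map $t\mapsto\C v\in\mathbb PH_\chi$ is locally biholomorphic.

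The space $H_\chi$ is defined over $\Q(e^{\pi i/3})$. For a dense set of $t$, the class of $v$ is therefore proportional to a class defined over this field, and the periods of $v$ form a lattice. The zeros of $v$ are fixed by the involution $w\mapsto-w$, which changes the sign of $v$. So the integral of $v$ between two zeros is half of a period. Thus $v$ is pulled back from a torus by a cover branched over one point, and $(\Ch,v)$ is an arithmetic Veech surface \cite{GJ}. Finally, the $q_t$ are pairwise non-proportional, while a Teichm\"uller curve has only finitely many branches through $C$.
\end{proof}

In this example $H_\chi\oplus\overline{H_\chi}$ is the cohomology of the square of a fixed elliptic curve, and $v$ moves in it. It remains an open question whether, in general, infinite families of Veech spectral covers of a given curve and degree can only arise in this way, from differentials which move in a constant factor of the Jacobian.

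\end{document}
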